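\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\parskip=\medskipamount
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\rad}{rad}
\def\F{\mathbb F}
\def\T{\mathbb T}
\def\A{\mathbb A}
\def\E{\mathbb E}

\begin{document}

\title{A note on circular summation over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $L^2$ maximal inequality for circular partial sums of double Fourier series is false over $\F_q((1/T))$, for every odd $q$.
\end{abstract}

\maketitle

\section{Introduction}

The circular partial sums of a double Fourier series are
\[
S_\lambda f(x)=\sum_{m_1^2+m_2^2<\lambda}\hat f(m)e^{2\pi i m\cdot x}.
\]
Do they satisfy the maximal inequality
\begin{equation}\label{1.1}
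\big\|\sup_\lambda |S_\lambda f|\big\|_2\le C\|f\|_2\,?
\end{equation}
In one variable this is the Carleson--Hunt theorem \cite{C,H}. In two variables both \eqref{1.1} and its weak type form are long-standing open problems; see \cite{L} and, for a recent account, \cite{Z}. The $L^p$ version fails for $p\ne2$ \cite{F}, while the $L^2$ inequality holds for dyadic radii \cite{C-R-V}. Zhang \cite{Z} has found divergent $L^2$ eigenfunction expansions for smooth metrics close to the flat one.

The question has an exact counterpart over function fields, a standard model for both time-frequency analysis and restriction theory. Let $\F=\F_q$ with $q$ odd, and put
\[
K=\F((1/T)),\qquad \A=\F[T],\qquad \T=\{x\in K:\deg x<0\}.
\]
From now on $\T$ denotes this compact group, with Haar measure of mass one. Let $\res x$ be the coefficient of $T^{-1}$ in $x$, fix a nontrivial additive character $e$ of $\F$, and write $\psi(x)=e(\res x)$. The characters of $\T^2$ are $\psi(m\cdot x)$, $m\in\A^2$.

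Enumerate $\F$ starting from $0$, and order $\A$ by comparing the highest coefficient at which two polynomials differ. This is the Paley ordering $\prec$, for which Carleson's theorem holds on $\T$ \cite{H-T}. Fix a non-square $\nu\in\F$ and define
\[
N(m)=m_1^2-\nu m_2^2,\qquad S_\lambda f(x)=\sum_{N(m)\prec\lambda}\hat f(m)\psi(m\cdot x)\quad(\lambda\in\A).
\]
Since $\deg N(m)=2\max_i\deg m_i$, these are finite sums. The circles $N(m)=\lambda$ are curved in the usual sense: a line meets one in at most two points. In particular Zygmund's $L^4$ inequality \cite{Zy} holds on each of them, with the same proof.

A \emph{ball} in $\A$ is a set $\omega=\{\lambda:\deg(\lambda-\lambda_0)<j\}$. It is an interval for $\prec$, so
\[
P_\omega f(x)=\sum_{N(m)\in\omega}\hat f(m)\psi(m\cdot x)
\]
is the difference of two partial sums. Our main result answers the question in this setting.

\begin{theorem}\label{T1}
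For every $M$ there is a trigonometric polynomial $f$ on $\T^2$ with $\|f\|_2=1$ and
\begin{equation}\label{1.2}
\big\|\sup_\omega|P_\omega f|\big\|_2\ge M .
\end{equation}
Hence \eqref{1.1} is false over $K$.
\end{theorem}

In one variable, the supremum of the Fourier projections onto balls is dominated pointwise by the Hardy--Littlewood maximal function. Thus even the elementary part of Carleson's inequality breaks down for circles.

The construction also gives Schr\"odinger waves which are concentrated at nearly all times. Zygmund's argument rules this out when all frequencies lie in $\A$.

\begin{theorem}\label{T2}
For every $\varepsilon>0$ there is a nonzero finite sum
\[
u(x,t)=\sum_{\xi\in K} c_\xi\,\psi(x\xi-t\xi^2)
\]
such that, for all $t\in\T$ outside a set of measure at most $\varepsilon$, the support of $u(\cdot,t)$ has density at most $\varepsilon$ in every translate of $\T$.
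\end{theorem}

We do not settle the Euclidean problem, nor the weak type inequality on $\T^2$. The proof uses finite additive subgroups of $K$, which $\mathbb R$ does not have. It does show that a proof of \eqref{1.1} over $\mathbb R$ would have to use some property of the reals not shared by $K$.

Some ingredients have clear precedents. Besicovitch sets entered the study of the disc multiplier in \cite{F}. Lemma~\ref{L5} is a linear form of the Venetian blind construction of sets with prescribed projections \cite{Fa}, and linear Besicovitch sets over power series rings appear in \cite{D-H}. The use of a moving envelope to single out times at which a quadratic Gauss sum is large goes back to Bourgain \cite{B}.

Section 2 gives an example in a finite vector space of large dimension, where the frequencies are ordered by a long list of quadratic polynomials. Sections 3 and 4 reproduce any such example in two variables.

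\section{A finite model}

Let $Q_1,\dots,Q_n$ be polynomials of degree at most $2$ on $G=\F^r$. A \emph{cell} is a set
\[
\Lambda=\{k\in G: Q_1(k)=a_1,\dots,Q_j(k)=a_j\},\qquad 0\le j\le n .
\]
For $y\in G$ put
\[
\mathcal M(y)=\max_{\Lambda\text{ a cell}}\Big|\sum_{k\in\Lambda}e(k\cdot y)\Big| .
\]

\begin{lemma}\label{L3}
For every $n$ one can choose $G$ and $Q_1,\dots,Q_n$ so that
\begin{equation}\label{2.1}
\E_{y\in G}\,\mathcal M(y)^2\ge\Big(1+n\,\frac{q-1}{q^2}\Big)|G| .
\end{equation}
\end{lemma}

\begin{proof}
For $n=0$ take $G=\{0\}$. Given an example for $n$, let $G'=G\times G\times\F$, with coordinates $(k,l,a)$ and dual coordinates $(y,z,c)$. Keep $Q_1(k),\dots,Q_n(k)$ and add
\[
Q_{n+1}(k,l,a)=a+k\cdot l .
\]
Denote the new maximal function by $\mathcal M'$.

The old cells give $\mathcal M'(y,0,0)\ge q|G|\,\mathcal M(y)$. If $c\ne0$, put $k_0=z/c$ and use the cell on which $Q_j(k)=Q_j(k_0)$ for $j\le n$ and $Q_{n+1}=0$. On this cell the phase is $k\cdot y+l\cdot(z-ck)$, and summation in $l$ leaves only $k=k_0$. Hence $\mathcal M'(y,z,c)\ge|G|$. Since $|G'|=q|G|^2$,
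\[
\E\,\mathcal M'^2\ge q|G|\,\E\,\mathcal M^2+\frac{q-1}q|G|^2
=|G'|\Big(\frac{\E\,\mathcal M^2}{|G|}+\frac{q-1}{q^2}\Big).\qedhere
\]
\end{proof}

\section{Degenerate quadratic phases}

All vector spaces in this section are finite dimensional over $\F$. To a polynomial $\Phi$ of degree at most $2$ we attach the symmetric bilinear form
\[
\Phi(\xi,\xi')=\tfrac12\big(\Phi(\xi+\xi')-\Phi(\xi)-\Phi(\xi')+\Phi(0)\big),
\]
and we write $\rad\Phi$ for its radical. A \emph{ball} in $\T$ is a set $t^0+T^{-h}\T$ with $t^0\in\T$ and $h\ge0$.

\begin{proposition}\label{P4}
Let $G=\F^r$, $r\ge1$, and $\varepsilon>0$. Let $\tau:G\to\A$ be a map whose coefficients are polynomials of degree at most $2$. There exist a subspace $V\subset K$ spanned by finitely many powers of $T$, a linear map $L:V\to G$ vanishing on $V\cap\T$, and a quadratic form $C:V\to\F$, such that the phase
\begin{equation}\label{3.1}
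\Phi_t(\xi)=C(\xi)-\res(t\xi^2)+\res\big(t\,\tau(L\xi)\big)\qquad(\xi\in V)
\end{equation}
satisfies
\begin{equation}\label{3.2}
L(\rad\Phi_t)=G
\end{equation}
for all $t\in\T$ outside a set of measure at most $\varepsilon$.
\end{proposition}

Call $t$ \emph{good} if \eqref{3.2} holds. We will enlarge $V$ many times. Each enlargement makes a fixed proportion of one ball good and changes nothing outside that ball. The next lemma provides this localization.

\begin{lemma}\label{L5}
Let $B=t^0+T^{-h}\T$ be a ball in $\T$, let $d\ge1$ and $D$ be integers, and put $\ell=dq^d$. Let $U$ and $Z$ be the spans of
\[
w_i=T^{D+i}\quad(0\le i<\ell)\qquad\text{and}\qquad z_j=T^{h-D-j}\quad(0\le j<\ell+h)
\]
respectively. There is a bilinear form $b:U\times Z\to\F$ for which the spaces
\[
U_t=\{w\in U:\ \res(twz)=b(w,z)\text{ for all }z\in Z\}
\]
satisfy $U_t=\{0\}$ for $t\in\T\setminus B$ and $\dim U_t\ge d$ for $t\in B$.
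\end{lemma}

\begin{proof}
Divide $[0,\ell)$ into $q^d$ intervals $I_\sigma$ of length $d$, indexed by the vectors $\sigma=(\sigma_0,\dots,\sigma_{d-1})\in\F^d$. Put $\gamma_{ij}=\sigma_{i-j}$ if $j\le i$ and both indices lie in the same $I_\sigma$, and $\gamma_{ij}=0$ otherwise. Define
\[
b(w_i,z_j)=\res(t^0w_iz_j)+\gamma_{ij}.
\]
For $t\in\T$ let $s_a=\res\big((t-t^0)T^{h+a}\big)$. Then $s_a=0$ for $a<-h$, and $t\in B$ exactly when $s_a=0$ for all $a<0$. The vector $\sum v_iw_i$ lies in $U_t$ if and only if
\begin{equation}\label{3.3}
\sum_{0\le i<\ell}(s_{i-j}-\gamma_{ij})v_i=0\qquad(0\le j<\ell+h).
\end{equation}

Let $t\notin B$, and let $a\in[-h,0)$ be the least index with $s_a\ne0$. If $v\neq0$, let $i$ be the largest index with $v_i\ne0$. The left side of \eqref{3.3} for $j=i-a$ is then $s_av_i\ne0$. So $U_t=\{0\}$.

Let $t\in B$, put $\sigma=(s_0,\dots,s_{d-1})$, and write $I_\sigma=[i_0,i_0+d)$. Consider vectors with $v_i=0$ for $i\ge i_0+d$. They satisfy \eqref{3.3} for every $j\ge i_0$. Indeed, $s_{i-j}=\gamma_{ij}=0$ when $i<j$, and $s_{i-j}=\gamma_{ij}$ when $j\le i<i_0+d$. There remain $i_0$ equations in $i_0+d$ unknowns, so $\dim U_t\ge d$.
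\end{proof}

We need two simple facts from linear algebra.

\begin{lemma}\label{L6}
\emph{(a)} Let $\Phi$ be a symmetric bilinear form on $X\oplus Z$ which vanishes on $Z\times Z$, and let $X_0=\{x\in X:\Phi(x,Z)=0\}$. The projection of $\rad\Phi$ to $X$ is $\rad(\Phi|_{X_0})$.

\emph{(b)} A uniformly random symmetric matrix over $\F$ of size at least $r$ has corank at least $r$ with probability at least $q^{-3r^2}$.
\end{lemma}

\begin{proof}
(a) We have $x+z\in\rad\Phi$ if and only if $x\in X_0$ and $\Phi(x,\cdot)=-\Phi(z,\cdot)$ on $X$. The functionals $\Phi(z,\cdot)$, $z\in Z$, are exactly the functionals on $X$ which vanish on $X_0$.

(b) Border a symmetric matrix of corank $c$ by a random column, its transpose and a random diagonal entry. The new corank is always at least $c-1$. It equals $c+1$ with probability $q^{-c-1}$, since for this the column must lie in the range of the matrix and the diagonal entry must take one particular value.

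Now condition on all but the last $r$ rows and columns. If the corank at this stage is at least $2r$, the final corank is at least $r$. Otherwise each of the last $r$ steps raises the corank with conditional probability at least $q^{-3r}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P4}]
Put $\kappa=\frac12q^{-3r^2}$. Let $(V,L,C)$ be any triple of the kind described in the Proposition, with no assumption on its good times, and let $B\subset\T$ be a ball. We claim that there is another such triple $(V',L',C')$ which has the same good times outside $B$, and whose good times in $B$ have measure at least $\kappa|B|$.

The claim suffices. Since $\Phi_t$ depends on finitely many coefficients of $t$, the times which are not good form a finite union of disjoint balls. Applying the claim to these balls one after another multiplies the measure of this set by at most $1-\kappa$. We start from $V=\{0\}$ and repeat this until the measure is at most $\varepsilon$.

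To prove the claim, take $U,Z,b$ from Lemma~\ref{L5} with $d=\dim V+r$. Choose $D$ so large that $U\subset\A$, $Z\subset\T$, the sum $V'=V\oplus U\oplus Z$ is direct, and $z\xi\in\T$ for all $z\in Z$ and $\xi\in V+Z$. For $\xi\in V$, $w\in U$, $z\in Z$ define
\begin{align*}
L'(\xi+w+z)&=L\xi+L_1w,\\
C'(\xi+w+z)&=C(\xi)+2b(w,z)+2\beta(\xi,w)+\alpha(w).
\end{align*}
Here the linear map $L_1:U\to G$, the bilinear form $\beta$ on $V\times U$ and the quadratic form $\alpha$ on $U$ are chosen uniformly and independently at random. Note that $L'$ vanishes on $V'\cap\T=(V\cap\T)\oplus Z$. Let $\Phi'_t$ be the corresponding phase \eqref{3.1}.

A product of two elements of $\T$ has residue zero. Therefore
\[
\Phi'_t(\xi+w+z',\,z)=b(w,z)-\res(twz)\qquad(z,z'\in Z).
\]
Lemma~\ref{L6}(a) applies with $X=V\oplus U$ and $X_0=V\oplus U_t$. Since $L'Z=0$, it gives
\begin{equation}\label{3.4}
L'(\rad\Phi'_t)=L'(\rad\Psi_t),
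\end{equation}
where $\Psi_t$ is the restriction of the bilinear form $\Phi'_t$ to $V\oplus U_t$.

If $t\notin B$, then $U_t=\{0\}$ and \eqref{3.4} equals $L(\rad\Phi_t)$, whatever the random choices. So the good times outside $B$ are unchanged.

Fix $t\in B$. The form $\Psi_t$ agrees with $\Phi_t$ on $V\times V$. For each value of $L_1$, its blocks on $V\times U_t$ and $U_t\times U_t$ are uniformly distributed and independent, because of $\beta$ and $\alpha$. In particular $\Psi_t$ is independent of $L_1$.

Write $V=V_0\oplus V_1$ with $V_0=\rad\Phi_t$, so that $\Psi_t$ is nondegenerate on $V_1$, and condition on the block on $V\times U_t$. For $w\in U_t$ let $\tilde w$ be the unique vector in $w+V_1$ orthogonal to $V_1$. The space
\[
W=\{w\in U_t:\Psi_t(w,V_0)=0\}
\]
has dimension at least $d-\dim V=r$. Both $W$ and the map $w\mapsto\tilde w$ are fixed by the conditioning. The form $\Psi_t(\tilde w,\tilde w')$ on $W$ differs from $\Psi_t(w,w')$ by a fixed form, so it is uniformly distributed. By Lemma~\ref{L6}(b), with probability at least $q^{-3r^2}$ its radical contains $r$ independent vectors $w^1,\dots,w^r$.

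In that event, apply Lemma~\ref{L6}(a) to $\{\tilde w:w\in U_t\}\oplus V_0$, with $V_0$ in the role of $Z$. This space is the orthogonal complement of $V_1$, so we obtain vectors
\[
\xi^i+w^i\in\rad\Psi_t,\qquad \xi^i\in V\qquad(1\le i\le r).
\]
Choose them as functions of $\Psi_t$ alone. Given $\Psi_t$, their images $L\xi^i+L_1w^i$ are independent and uniform in $G$. They span $G$ with probability $\prod_{i=1}^r(1-q^{-i})\ge\frac12$.

By \eqref{3.4}, each $t\in B$ is therefore good with probability at least $\kappa$. By Fubini's theorem, some choice of $L_1,\beta,\alpha$ satisfies the claim.
\end{proof}

\section{The example}

Let $V,L,C$ be given by Proposition~\ref{P4}. For $\Lambda\subset G$, $x\in K$ and $t\in\T$, consider the Gauss sum
\[
u_\Lambda(x,t)=\sum_{\xi\in V,\ L\xi\in\Lambda}e\big(\Phi_t(\xi)\big)\psi(x\xi).
\]
If $t$ is good, there is a linear map $J:G\to\rad\Phi_t$ with $LJ=\mathrm{id}$. Then $V=JG\oplus\ker L$, and
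\[
\Phi_t(Jk+\xi)=\Phi_t(\xi)+\phi(k)\qquad(k\in G,\ \xi\in V),
\]
where $\phi(k)=\Phi_t(Jk)-\Phi_t(0)$ is linear in $k$. Define $y(x)\in G$ and $\Theta(x)$ by
\[
k\cdot y(x)=\phi(k)+\res(x\,Jk),\qquad
\Theta(x)=\sum_{\xi\in\ker L}e\big(\Phi_t(\xi)\big)\psi(x\xi).
\]
Then, for all $\Lambda\subset G$ simultaneously,
\begin{equation}\label{4.1}
u_\Lambda(x,t)=\Theta(x)\sum_{k\in\Lambda}e\big(k\cdot y(x)\big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T1}]
Take $G$ and $Q_1,\dots,Q_n$ from Lemma~\ref{L3}, with $n\ge1$, and apply Proposition~\ref{P4} with
\[
\tau(k)=\sum_{j=1}^nQ_j(k)T^{n-j},\qquad\varepsilon=\tfrac12 .
\]
Let $[\xi^2]\in\A$ be the polynomial part of $\xi^2$, and put $\eta(\xi)=\tau(L\xi)-[\xi^2]$. For $t\in\T$ we have $\Phi_t(\xi)=C(\xi)+\res(t\eta(\xi))$.

Choose $R\ge1$ so large that $T^RV\subset\A$ and $\deg\eta(\xi)<R$ on $V$. Define
\[
m(\xi)=\Big(T^R\xi,\ \eta(\xi)-\frac{T^{2R}}{2\nu}\Big)\in\A^2,\qquad
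f(x)=\sum_{\xi\in V}e\big(C(\xi)\big)\psi\big(m(\xi)\cdot x\big).
\]
The frequencies are distinct, so $\|f\|_2^2=|V|$. Expanding the squares,
\[
N(m(\xi))=-\frac{T^{4R}}{4\nu}+T^{2R}\tau(L\xi)+\Big\{T^{2R}\big(\xi^2-[\xi^2]\big)-\nu\eta(\xi)^2\Big\},
\]
and the term in braces has degree less than $2R$.

Let $\Lambda$ be the cell $\{Q_1=a_1,\dots,Q_j=a_j\}$. It follows that $L\xi\in\Lambda$ if and only if $N(m(\xi))$ belongs to the ball
\[
\omega=\Big\{\lambda:\ \deg\Big(\lambda+\frac{T^{4R}}{4\nu}-\sum_{i\le j}a_iT^{2R+n-i}\Big)<2R+n-j\Big\}.
\]
Hence $|P_\omega f(x_1,t)|=|u_\Lambda(T^Rx_1,t)|$. For good $t$, \eqref{4.1} gives
\begin{equation}\label{4.2}
\sup_\omega|P_\omega f(x_1,t)|\ge|\Theta(T^Rx_1)|\ \mathcal M\big(y(T^Rx_1)\big).
\end{equation}

When $x_1$ is uniform in $\T$, the functional $\xi\mapsto\res(T^Rx_1\xi)$ is uniform in the dual of $V$, because $T^RV\subset\A$. Its restrictions to $JG$ and to $\ker L$ are therefore uniform and independent. Thus $y(T^Rx_1)$ is uniform in $G$ and independent of $\Theta(T^Rx_1)$, and
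\[
\int_\T|\Theta(T^Rx_1)|^2\,dx_1=|\ker L|=\frac{|V|}{|G|}.
\]
Square \eqref{4.2} and integrate over $x_1\in\T$ and over the good $t$. By \eqref{2.1},
\[
\big\|\sup_\omega|P_\omega f|\big\|_2^2\ge\frac12\,\frac{|V|}{|G|}\,\E\,\mathcal M^2
\ge\frac12\Big(1+n\,\frac{q-1}{q^2}\Big)\|f\|_2^2 .
\]
Since $n$ is arbitrary, \eqref{1.2} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Apply Proposition~\ref{P4} with $\tau=0$ and $q^{-r}\le\varepsilon$, and take $u=u_G$. For good $t$, \eqref{4.1} shows that $u(x,t)=0$ unless $y(x)=0$. Since $L$ vanishes on $V\cap\T$, we have $Jk\notin\T$ for $k\ne0$, so the character $x\mapsto\psi(x\,Jk)$ is nontrivial on $\T$. Consequently $y(x)$ is uniform in $G$ as $x$ runs over any translate of $\T$. The support of $u(\cdot,t)$ therefore has density at most $q^{-r}$ there.
\end{proof}

\end{document}
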